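\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Degrees of freedom for the 3D NSE]{The sharp number of degrees of freedom for the 3D Navier--Stokes equations and the failure of the Landau--Lifshitz bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landau and Lifshitz predicted that a three-dimensional flow in a box of size $L$ has about $(L/\eta)^3$ degrees of freedom, where $\eta$ is the Kolmogorov length. We show that this is false as a bound on the attractor dimension, and we find the correct exponents for periodic flows. If the flow has intermittency dimension $d\in[0,3]$ uniformly in time, and dissipation wavenumber $\kappa_d$, then the sharp order is $(L\kappa_d)^{3(d+2)/5}$. This equals $(L/\eta)^3$ only for $d=3$, and equals $(L/\eta)^{24/5}$ for $d=0$. It is attained by the Lyapunov dimension for steady forces, and by the dimension of an unstable manifold for smooth time-periodic forces. If only time averages are controlled, the sharp order is $(L/\eta)^{12d/(5d-3)}$ for $d\ge1$, and there is no bound at all for $d<1$.

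\bigskip

CLASSIFICATION CODE: 35Q30, 37L30, 76F20.
\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid of viscosity $\nu$ in the periodic box $\T^3=[0,L]^3$, driven by a force $f$, obeys the Navier--Stokes equations (NSE)
\begin{equation}\label{nse}
\left\{
\begin{array}{l}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\\
\nabla\cdot u=0.
\end{array}
\right.
\end{equation}
Throughout, $u$ and $f$ have zero mean, and $f$ is smooth and either steady or periodic in time.

According to Kolmogorov \cite{K41}, viscosity suppresses all motion below the length
\[
\eta=(\nu^3/\varepsilon)^{1/4},\qquad \varepsilon=\nu L^{-3}\av{\|\nabla u\|_2^2},
\]
where $\av{\cdot}$ is the time average. Landau and Lifshitz \cite{LL} concluded that the flow has about $(L/\eta)^3$ degrees of freedom. In terms of the attractor $\A$, their prediction is the inequality
\begin{equation}\label{LLbound}
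\dim\A\lesssim 1+(L/\eta)^3 .
\end{equation}

Rigorous work on \eqref{LLbound} goes back to Ruelle \cite{Ru}, Lieb \cite{Li}, and Constantin, Foias, Manley, and Temam \cite{CFMT,CFT}. It gives the exponent $3$ for invariant sets of regular solutions, but only after $\varepsilon$ is replaced by a larger quantity built from the $L^\infty$ or $L^{5/2}$ norm of $\nabla u$. Using only a bound on the enstrophy, Gibbon and Titi \cite{GT} obtained the exponent $4.8$; see Tran \cite{Tr} for a discussion of this gap. The classical lower bounds \cite{BV,GhT,Liu} count unstable eigenvalues of space-filling steady flows and do not contradict \eqref{LLbound}.

The gap comes from intermittency. If the number of eddies of size $l$ is proportional to $l^{-d}$, then dissipation sets in at the wavenumber
\[
\kappa_d=\Big(\nu^{-2}L^{-d}\av{\|\nabla u\|_2^2}\Big)^{\frac1{d+1}},\qquad\text{so that}\qquad (L\kappa_d)^{d+1}=(L/\eta)^4 .
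\]
Counting eddies, as in Kraichnan \cite{Kr} and Paladin and Vulpiani \cite{PV}, suggests $(L\kappa_d)^d$ degrees of freedom. Counting Fourier modes suggests $(L\kappa_d)^3$. Cheskidov and Dai \cite{CD} supported the second count by constructing a time-dependent determining wavenumber whose average is bounded by $\kappa_d$ for $0<d<3$, and by $\kappa_3$ up to a logarithm; see also \cite{CDK,CP}. We show that for $d<3$ the truth lies strictly between the two counts, when the intermittency is uniform in time, and that it is larger than \eqref{LLbound} allows.

Let $G=L^{1/2}\nu^{-2}\av{\|f\|_{H^{-1}}^2}^{1/2}$ be the Grashof number, and let $\A(t)$ be the pullback attractor (see Section~\ref{sec:upper}).

\begin{Theorem}\label{thm:LL}
There are smooth time-periodic forces with $G$ arbitrarily large and $\sup_t\|f\|_{H^{-1}}^2\lesssim\av{\|f\|_{H^{-1}}^2}$ such that
\[
\dim_H\A(t)\gtrsim G^{12/5}\ge (L/\eta)^{24/5}\qquad\text{for all }t.
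\]
Here $\eta$ is the Kolmogorov length of any solution on the attractor.
\end{Theorem}

To state the sharp result, we measure intermittency as in \cite{CD}, by the saturation of Bernstein's inequality. With $u_q$ the Littlewood--Paley blocks of $u$ and $\lambda_q\sim2^q/L$, put
\[
Z_d(u)=\|\nabla u\|_2^2+L^d\sum_q\lambda_q^{d-1}\|u_q\|_\infty^2 .
\]
We say that $u$ has intermittency dimension at least $d$ \emph{uniformly in time}, or \emph{on average}, if respectively
\begin{align}
\sup\nolimits_t Z_d(u)&\le C_*\av{\|\nabla u\|_2^2},\label{Ud}\\
\av{Z_d(u)}&\le C_*\av{\|\nabla u\|_2^2}.\label{Ad}
\end{align}
Here $C_*$ is a fixed, sufficiently large constant. The dimension defined in \cite{CD} satisfies \eqref{Ad}. For $d=0$, condition \eqref{Ad} always holds, and \eqref{Ud} says only that the enstrophy never exceeds a fixed multiple of its mean.

Let $u$ be a smooth periodic solution, possibly steady, with Floquet multipliers $|\mu_1|\ge|\mu_2|\ge\cdots$. Define
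\[
N(u)=\#\{j:|\mu_j|>1\},\qquad D(u)=\max\{n:|\mu_1\cdots\mu_n|>1\},
\]
with $\max\emptyset=0$. Thus $N(u)\le D(u)$. The number $N(u)$ is the dimension of the unstable manifold of $u$, and it bounds $\dim_H\A(t)$ from below. The number $D(u)$ is the integer version of the Lyapunov dimension, which is the quantity estimated in \cite{CFMT,CFT,GT,Tr}.

\begin{Theorem}\label{thm:main}
Consider smooth periodic solutions of \eqref{nse}.

\emph{(a)} Let $0\le d\le3$. If $u$ satisfies \eqref{Ud}, then
\[
D(u)\lesssim (L\kappa_d)^{\frac{3(d+2)}5}=(L/\eta)^{\frac{12(d+2)}{5(d+1)}} .
\]
There are such solutions, with $L\kappa_d$ arbitrarily large, for which $N(u)$ is of this order. There are also steady ones for which $D(u)$ is of this order.

\emph{(b)} Let $1\le d\le3$. If $u$ satisfies \eqref{Ad}, then
\[
D(u)\lesssim (L\kappa_d)^{\frac{3d(d+1)}{5d-3}}=(L/\eta)^{\frac{12d}{5d-3}} .
\]
There are such solutions, with $L\kappa_d$ arbitrarily large, for which $N(u)$ is of this order.

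\emph{(c)} Let $0\le d<1$. There are solutions satisfying \eqref{Ad} for which $N(u)$ is arbitrarily large while $G$ and $L/\eta$ are arbitrarily small.
\end{Theorem}

In particular, the exponent $4.8$ of Gibbon and Titi cannot be lowered, and the Landau--Lifshitz exponent holds only in Kolmogorov's regime $d=3$.

The upper bounds follow from the classical trace method. The lower bounds require more than a count of unstable eddies: the flow behind Theorem~\ref{thm:LL} is, most of the time, a \emph{single} vortex of size $1/\lambda$ at a fixed Reynolds number. It has enstrophy $\sim\lambda$ and grows perturbations at the rate $\sim\lambda^2$. This outweighs the combined damping of $\sim\lambda^{6/5}$ large-scale modes. The next theorem lets us share the growth among all of them.

\begin{Theorem}\label{thm:real}
Let $U$ be a smooth periodic solution and let $\delta>0$. There is a smooth periodic solution $u$, for another force, that coincides with time translates of $U$ except on a fraction $\delta$ of its period and satisfies $N(u)\ge D(U)$.
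\end{Theorem}

The size of $u$ and of its force on the exceptional set is bounded independently of $\delta$; see \eqref{size}.

Several earlier ideas enter the proofs. Turaev and Zelik \cite{TZ} reached the order of the Lyapunov dimension for abstract damped wave equations by designing the nonlinearity. The equalization of Lyapunov exponents along long periodic orbits appears in \cite{BDP,BB}, and our final step is a form of single-input pole placement \cite{W}. The transfer between Fourier modes in Lemma~\ref{lem:steer} follows Rowan \cite{Ro}. Lemma~\ref{lem:sub} uses controls that are observable in the spirit of \cite{KNS}; a related Lie algebra is studied in two dimensions in \cite{PR}. The unstable vortex is that of Albritton, Bru\'e, and Colombo \cite{ABC}, which builds on work of Vishik.

Our forces act at small scales and have long periods. For steady forces we disprove \eqref{LLbound} for the Lyapunov dimension only. We do not decide whether the Hausdorff dimension can violate \eqref{LLbound} for a steady force.

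\section{Preliminaries}

\subsection{Notation}
We rescale so that $L=2\pi$ and $\nu=1$, and write $\E=\av{\|\nabla u\|_2^2}\sim(L/\eta)^4$. Constants in $\lesssim$ and $\sim$ depend at most on $C_*$. Time averages are taken over a period, or as an upper limit over long times. Let $H$ be the space of real, divergence-free, zero mean fields in $L^2(\T^3)$, with inner product $(\cdot,\cdot)$ and Leray projector $\mathbb P$. Put
\[
A=-\Delta,\qquad B_Vw=\mathbb P\dv(V\otimes w+w\otimes V),\qquad \|f\|_{H^{-1}}=\|A^{-1/2}f\|_2 .
\]
For $w,\xi\in H$, we write $w\xi^*$ for the operator $v\mapsto(v,\xi)w$.

\subsection{Littlewood--Paley decomposition}
Let $u=\sum_qu_q$, where $u_q$ has frequencies of size $\lambda_q=2^q$. We use the standard embeddings
\begin{equation}\label{LP}
\|u\|_r^2\le C_r\sum_q\|u_q\|_r^2\quad(2\le r<\infty),\qquad \|u\|_{BMO}^2\lesssim\sum_q\|u_q\|_\infty^2 .
\end{equation}

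\subsection{Flows, controls, and propagators}
A \emph{flow} is a divergence-free, zero mean field $V(t,x)$ that is Lipschitz in $t$ with values in $C^\infty(\T^3)$. It solves \eqref{nse} with the force
\[
F[V]=V_t+AV+\mathbb P(V\cdot\nabla V).
\]
The \emph{propagator} $\Phi_V$ of a flow on $[0,\tau]$ is the map $w(0)\mapsto w(\tau)$ for
\begin{equation}\label{lin}
w_t+Aw+B_Vw=0 .
\end{equation}
It is of trace class on $H$ and depends smoothly on $V\in L^\infty_{t,x}$. By backward uniqueness \cite{T}, both $\Phi_V$ and its adjoint are injective.

A \emph{control} is a flow that vanishes at both ends of its time interval. Its \emph{cost} is
\[
\operatorname*{ess\,sup}_t\Big(\sum_k|k||\hat V(t,k)|+\|F[V](t)\|_{H^{-1}}\Big).
\]
Concatenating controls multiplies their propagators, and the cost of the result is the largest of the costs. For $d\le3$, the quantity
\[
S_d[V]=Z_d(V)+\|F[V]\|_{H^{-1}}^2
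\]
is bounded by a constant times the square of the cost.

\subsection{Compact operators}
We write $\mu_i(\Phi)$ and $s_i(\Phi)$ for the eigenvalues and singular values of $\Phi$, in order of decreasing modulus. We refer to \cite{S} for exterior powers and determinants. For $I=\{i_1<\dots<i_m\}$, put $w_I=w_{i_1}\wedge\dots\wedge w_{i_m}$.

\begin{Lemma}\label{lem:powers}
Let $\Phi$ be of trace class with $\mu_n\ne0$, and let $n'$ be the number of its eigenvalues of modulus at least $|\mu_n|$. Put $\sigma_m(j)=s_1(\Phi^j)\cdots s_m(\Phi^j)$. Then, as $j\to\infty$,
\begin{equation}\label{sing}
s_i(\Phi^j)^{1/j}\to|\mu_i|\quad(i\le n'),\qquad \sum_{i>n}s_i(\Phi^j)=O\big(s_n(\Phi^j)\big).
\end{equation}
There are orthonormal families $(w_i)_{i\le n'}$, $(\xi_i)_{i\le n'}$ and numbers $\alpha_I\in[0,1]$ such that, along a subsequence and in trace norm,
\begin{equation}\label{Omega}
\frac{\wedge^m\Phi^j}{\sigma_m(j)}\to\Omega_m=\sum_{|I|=m}\alpha_I\,w_I\xi_I^*,\qquad 1\le m\le n.
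\end{equation}
Moreover $\alpha_{\{1,\dots,m\}}=1$, and if $|\mu_1|>|\mu_2|$, then $\alpha_I=0$ unless $1\in I$.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the Riesz projection for the first $n'$ eigenvalues. The spectral radius formula for exterior powers gives \eqref{sing} for $\Phi^j\Pi$. The trace norm of $\Phi^j(I-\Pi)$ is $O(\rho^j)$ with $\rho<|\mu_n|$, which is negligible compared with every nonzero singular value of $\Phi^j\Pi$. Expanding $\wedge^m$ multilinearly, we may therefore replace $\Phi^j$ by $\Phi^j\Pi$ in all claims. The singular vectors of $\Phi^j\Pi$ lie in the ranges of $\Pi$ and $\Pi^*$. Pass to a subsequence along which they converge, together with the ratios $\sigma_m^{-1}\prod_{i\in I}s_i$. If $1\notin I$, this ratio is at most $s_2/s_1$.
\end{proof}

For a bounded operator $\Psi$, formula \eqref{Omega} gives
\begin{equation}\label{minors}
\Tr(\wedge^m\Psi\;\Omega_m)=\sum_{|I|=m}\alpha_I\det g_{II},\qquad g_{il}=(\Psi w_l,\xi_i).
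\end{equation}

We also use the operator form of Hurwitz's theorem. Let $T_j(z)\to T(z)$ in norm, locally uniformly, where all the families are compact and analytic in $\re z>0$. If $I-T(z)$ is invertible for some $z$ but not for $z=z_0$, then for large $j$ the operator $I-T_j(z)$ fails to be invertible at points $z_j\to z_0$. This follows from the analytic Fredholm theorem and the maximum principle for the inverses.

\section{Pullback attractor, Lyapunov dimension, and the upper bounds}\label{sec:upper}

The pullback attractor $\A(t)$ consists of the values at time $t$ of all Leray--Hopf solutions that are defined and bounded in $L^2$ on the whole time axis \cite{CK}. For each such solution the energy inequality gives $\av{\|\nabla u\|_2^2}\le\av{\|f\|_{H^{-1}}^2}$, that is,
\begin{equation}\label{etaG}
(L/\eta)^4\le G^2 .
\end{equation}

Let $u$ be a smooth periodic solution. Near $u(t)$ the period map is smooth in $H^1$ and has a compact derivative. Hence it has a local unstable manifold, which is a graph over the unstable subspace \cite{H}. Every point of this manifold has a past that converges to $u$, and a bounded Leray--Hopf future. Therefore
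\begin{equation}\label{dimN}
\dim_H\A(t)\ge N(u).
\end{equation}

\begin{Lemma}\label{lem:trace}
Let $u=u^\flat+u^\sharp$ be smooth with period $T$. Then $T^{-1}\log|\mu_1\cdots\mu_n|$ is bounded above by each of
\begin{align}
&-cn^{5/3}+C\av{\|\nabla u^\flat\|_{5/2}^{5/2}+\|u^\sharp\|_5^5},\label{tr1}\\
&-cn^{5/3}+C\av{n^{1/3}\|\nabla u^\flat\|_3^2+n\|u^\sharp\|_{BMO}^2}.\label{tr2}
\end{align}
\end{Lemma}

\begin{proof}
By the trace formula \cite{T}, it suffices to bound $-E+b(u)$ over orthonormal families $\varphi_1,\dots,\varphi_n$ in $H$, where
\[
E=\sum_j\|\nabla\varphi_j\|_2^2,\qquad b(v)=-\sum_j\int(\varphi_j\cdot\nabla v)\cdot\varphi_j=\sum_j\int(\varphi_j\cdot\nabla\varphi_j)\cdot v .
\]
Let $\rho=\sum|\varphi_j|^2$. The Lieb--Thirring inequality \cite{T} gives $n^{5/3}\lesssim\int\rho^{5/3}\lesssim E$, and then $\|\rho\|_{3/2}\lesssim n^{1/6}E^{1/2}$ by interpolation. H\"older's inequality and the div--curl lemma \cite{CLMS} bound $|b(v)|$ by a constant times each of
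\[
\|\nabla v\|_{5/2}E^{3/5},\qquad \|v\|_5E^{4/5},\qquad \|\nabla v\|_3\,n^{1/6}E^{1/2},\qquad \|v\|_{BMO}\,n^{1/2}E^{1/2}.
\]
Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Let $u^\flat$ be the sum of the blocks with $\lambda_q\le\Lambda$. Put $a_q=\lambda_q^2\|u_q\|_2^2+\lambda_q^{d-1}\|u_q\|_\infty^2$, so that $\sum a_q\lesssim Z_d$. Interpolation gives $\|u_q\|_r^2\le\lambda_q^{-4/r+(1-d)(1-2/r)}a_q$. By \eqref{LP},
\begin{align*}
\|\nabla u^\flat\|_{5/2}^2&\lesssim\Lambda^{\frac{3-d}5}Z_d,&\|u^\sharp\|_5^2&\lesssim\Lambda^{-\frac{1+3d}5}Z_d,\\
\|\nabla u^\flat\|_3^2&\lesssim\Lambda^{\frac{3-d}3}Z_d,&\|u^\sharp\|_{BMO}^2&\lesssim\Lambda^{1-d}Z_d,
\end{align*}
where the last estimate requires $d\ge1$. Let $n=D(u)\ge1$. Under \eqref{Ud}, take $\Lambda=\E^{1/(d+1)}$ in \eqref{tr1} to get $n^{5/3}\lesssim\Lambda^{d+2}$. Under \eqref{Ad} with $d\ge1$, take $\Lambda=n^{1/d}$ in \eqref{tr2} to get $n^{5/3}\lesssim n^{1/d}\E$. These are the bounds in (a) and (b).
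\end{proof}

\section{Proof of Theorem \ref{thm:real}}\label{sec:real}

Let $n=D(U)$. We may assume $n\ge2$, since otherwise $u=U$ works. We prove the theorem together with the bound
\begin{equation}\label{size}
\sup_tS_d[u]\lesssim n^{2/3}+\sup_t\big(S_d[U]+\|U\|_4^4\big),\qquad 0\le d\le3 .
\end{equation}
We need two facts about controls. Small controls move any finite matrix of a propagator in all directions. Controls of cost $O(K)$ steer one vector toward any direction in a space of dimension $\sim K^3$.

\subsection{Small controls}
Let $W_1,W_2,\dots$ list the real Fourier basis of $H$, each element infinitely often. Choose distinct $t_j\in(0,1)$ so that the times attached to each basis element are dense, and put
\[
V_*(t)=t(1-t)\sum_j\epsilon_j|t-t_j|W_j,\qquad 0\le t\le1 .
\]
We take $\epsilon_j>0$ such that $\sum_{j,k}\epsilon_je^{|k|}|\hat W_j(k)|$ is small. In particular, $V_*$ has cost less than $1$. Let $\RR$ be the set of controls $V_*+W$ of cost less than $1$, where $W$ is a trigonometric polynomial in $x$ with coefficients in $C_c^\infty(0,1)$.

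\begin{Lemma}\label{lem:sub}
Let $(w_l)$ and $(\xi_i)$ be finite linearly independent families in $H$. The map $V\mapsto\big((\Phi_Vw_l,\xi_i)\big)_{i,l}$ has a surjective derivative at every $V\in\RR$.
\end{Lemma}

Thus every $V\in\RR$ lies in a finite-dimensional family in $\RR$ on which these matrix entries are local coordinates.

\begin{proof}
Suppose the derivative is not surjective at $V$. Let $w_l(t)$ solve \eqref{lin} with $w_l(0)=w_l$, and let $\xi_i(t)$ solve the adjoint equation with $\xi_i(1)=\xi_i$. By Duhamel's formula, there is a nonzero matrix $(\gamma_{il})$ such that
\[
\Gamma(t)=\sum\gamma_{il}\,w_l(t)\xi_i(t)^*
\]
satisfies $\Tr(B_W\Gamma(t))=0$ for all $t\in(0,1)$ and all trigonometric polynomials $W\in H$. The operator $\Gamma(t)$ has finite rank, and it is nonzero by backward uniqueness. Since $V$ is analytic in $x$, the Gevrey energy estimate \cite{FT} shows that the Fourier coefficients of $w_l(t)$ and $\xi_i(t)$ decay exponentially for $0<t<1$. We will show that $\Gamma(t)=0$.

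Complexify $H$, and let $H_k=\{v\in\mathbb C^3:v\cdot k=0\}$ for $k\ne0$, with $H_0=\{0\}$. A \emph{shift by $q$} is an operator $ve^{ik\cdot x}\mapsto(X(k)v)e^{i(k+q)\cdot x}$ whose \emph{blocks} $X(k):H_k\to H_{k+q}$ grow at most polynomially. For $q\ne0$, its \emph{slice through $k$} is obtained by keeping only the blocks $X(k')$ with $(k'-k)\cdot q=0$. Let $\NN$ be the space of finite sums of shifts $X$ such that $\Tr(X\Gamma(t))=0$ for all $t\in(0,1)$. It contains every $B_W$.

\emph{Step 1: $\NN$ is closed under commutators with $B_W$ and under slicing.}
For $X\in\NN$, differentiation gives
\[
\Tr\big([A+B_{V(t)},X]\Gamma(t)\big)=0 .
\]
Since $\Gamma$ is $C^1$ in time, the one-sided derivatives of the left side at $t_j$ differ by $2\epsilon_jt_j(1-t_j)\Tr([B_{W_j},X]\Gamma(t_j))$. This must vanish. By density, $[B_W,X]\in\NN$ for every $W$, and hence also $[A,X]\in\NN$.

If $X$ is a shift by $q$, then commuting with $A$ multiplies $X(k)$ by the integer $r=2k\cdot q+|q|^2$, which labels the slices $X_r$. Thus $\sum_rr^m\Tr(X_r\Gamma(t))=0$ for all $m\ge0$. The function $\sum_re^{ir\vartheta}\Tr(X_r\Gamma(t))$ is analytic in $\vartheta$ and vanishes to infinite order at $0$. Therefore every $X_r$ belongs to $\NN$.

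\emph{Step 2: the blocks of $B_W$.}
For $W=ae^{iq\cdot x}$ with $a\in H_q$, the operator $B_W$ is the shift by $q$ with blocks
\[
b_a(k,q)v=iP_{k+q}\big[(a\cdot k)v+(v\cdot q)a\big],
\]
where $P_{k+q}$ is the orthogonal projection onto $H_{k+q}$. Assume $e=k\times q\ne0$. We record two facts.

\begin{itemize}
\item[(i)] If $v\cdot q\ne0$ and $|q|\ne|k|$, then the vectors $b_a(k,q)v$, $a\in H_q$, fill $H_{k+q}$.
\item[(ii)] If $\zeta\in H_{k+q}$ and $\zeta\cdot e\ne0$, then the functionals $v\mapsto\zeta\cdot b_a(k,q)v$, $a\in H_q$, fill the dual of $H_k$.
\end{itemize}

Indeed, $b_ev=i(v\cdot q)e$. Let $J$ be the rotation by $\pi/2$ in the plane of $k$ and $q$. Writing $v$ as a combination of $Jk$ and $e$, we find
\[
J(k+q)\cdot b_{Jq}v=i(v\cdot q)(|q|^2-|k|^2),\qquad b_{Jq}e=i(Jq\cdot k)e\ne0 .
\]
The first identity gives (i). The second gives (ii), because $b_ee=0$.

\emph{Step 3: $\NN$ contains an operator with exactly one block.}
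Below, \emph{generic} means outside the zero set of a nonzero polynomial. Fix $k\ne0$. Choose successively generic $q_1,q_2,q_3$ with positive coordinates, and shifts $B_1,B_2,B_3$ by these vectors as in Step 2. We can arrange that the $q_i$ are linearly independent and that $B_3B_2B_1$ has a nonzero block at $k$.

Let $X_1$, $X_2$, $X_3$ be the slices through $k$ of $B_1$, $[B_2,X_1]$, and $[B_3,X_2]$. They belong to $\NN$. Their blocks are supported on one plane, on at most two lines, and on at most four points, respectively. Both $X_1(k')$ and $X_2(k')$ vanish when $(k'-k)\cdot q_1>0$. In particular $X_1(k+q_2)=0$ and $X_2(k+q_3)=0$, so $X_3(k)=(B_3B_2B_1)(k)\ne0$.

Let $\Sigma$ be the finite support of $X_3$. For generic $q$, the commutator of $X_3$ with $B_{ae^{iq\cdot x}}$ is supported in $\Sigma\cup(\Sigma-q)$, and its slice through $k$ contains no other point of this set. Taking $a=(k+q_1+q_2+q_3)\times q$, we obtain an element of $\NN$ with a single block, of rank one.

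\emph{Step 4: conclusion.}
Let $\NN(l,k)$ be the space of maps $H_k\to H_l$ that belong to $\NN$ when viewed as operators with a single block. If $X\in\NN(l,k)$, then $[B_{ae^{iq\cdot x}},X]$ has two blocks. They lie in different slices when $q\cdot(l-k+q)\ne0$. In that case
\begin{equation}\label{moves}
b_a(l,q)X\in\NN(l+q,k),\qquad Xb_a(k-q,q)\in\NN(l,k-q).
\end{equation}

Start from the rank one element of some $\NN(l_0,k_0)$ found in Step 3, and fix nonzero $l'\ne k'$. Choose a generic $l$ and then a generic $k$. Apply \eqref{moves} along the path
\[
(l_0,k_0)\to(l,k_0)\to(l,k)\to(l',k)\to(l',k').
\]
The hypotheses of (i), (ii), and \eqref{moves} are generic conditions at each move. For the last move the condition in \eqref{moves} is $(k-k')\cdot(l'-k')\ne0$. By (i) and (ii), the spaces $\NN(l,k)$, $\NN(l',k)$, and $\NN(l',k')$ contain all linear maps.

Hence $\Gamma(t)$ is block diagonal. As it has finite rank, only finitely many diagonal blocks $\Gamma_{kk}(t)$ are nonzero. Given $k$, choose a generic $l$, so that $\Gamma_{ll}(t)=0$. Commuting an arbitrary $X\in\NN(l,k)$ with a shift by $k-l$ gives $\Tr\big(b_a(l,k-l)X\,\Gamma_{kk}(t)\big)=0$. By (i), $\Gamma_{kk}(t)=0$. Thus $\Gamma(t)=0$, a contradiction.
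\end{proof}

\subsection{Steering one vector}
For $K\ge1$, let $\Sg_K$ be the norm closure of the set of real multiples of propagators of controls of cost at most $C_0K$. Here $C_0$ is a large absolute constant. The set $\Sg_K$ is closed under products and contains $e^{-tA}$ for $t>0$. Put $\psi=e_2\cos x_3$.

\begin{Lemma}\label{lem:steer}
For every $K\ge1$ there is a subspace $Y\subset H$ with $\dim Y\gtrsim K^3$ such that $y\psi^*\in\Sg_K$ for all $y\in Y$.
\end{Lemma}

\begin{proof}
For nonzero $k\in\Z^2\times\{0\}$, put $\phi_k=e_3\cos(k\cdot x)$.

\emph{Step 1: $\phi_{e_1}\psi^*\in\Sg_1$.}
Let $\Pi$ be the projection onto the modes $|k|=1$. For a fixed trigonometric polynomial $V$, put $Q=\Pi B_V\Pi$. First order perturbation theory for the lowest eigenvalue of $A$ gives
\[
e^{s/\epsilon}e^{-(s/\epsilon)(A+\epsilon B_V)}\to e^{-sQ}\Pi\qquad\text{in norm as }\epsilon\to0 .
\]
Switching $\epsilon V$ on and off in unit time changes this limit only by a scalar factor. So $e^{-sQ}\Pi\in\Sg_1$ for $s>0$. If $Q^2=0$, we divide by $s$ and let $s\to\infty$ to get $Q\in\Sg_1$.

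Take $V_1=e_1\cos x_2\cos x_3$ and $V_2=e_3\sin x_1\sin x_2$. For $w=\Pi w$, the term $V_i\cdot\nabla w$ has only frequencies with $|k|^2=3$. Hence $Q_iw=\Pi(w\cdot\nabla V_i)$. This field is parallel to $V_i$, and $V_i$ is constant in that direction, so $Q_i^2=0$. If $\alpha$ and $\alpha'$ are the coefficients of $e_2\cos x_3$ and $e_3\cos x_2$ in $w$, then
\[
Q_1w=-\tfrac12(\alpha\sin x_2+\alpha'\sin x_3)e_1,\qquad Q_2Q_1w=-\tfrac14\alpha\,e_3\cos x_1 .
\]
Thus $Q_2Q_1$ is a nonzero multiple of $\phi_{e_1}\psi^*$.

\emph{Step 2: if $\phi_k\psi^*\in\Sg_K$ and $|k|\le2K$, then $\phi_{k'}\psi^*\in\Sg_K$ for some $k'$ with $|k'|>|k|$.}
Let $\tilde k=e_3\times k$. Choose $e\in\{\pm e_1,\pm e_2\}$ to maximize $e\cdot\tilde k$, and put $q=\tilde k+e-k$. The numbers
\[
\beta_j=|k+jq|^2-|k|^2=j(j-1)|q|^2+j\beta_1,\qquad j\in\Z,
\]
satisfy $0<\beta_1\le3|k|$ and $\beta_1<|q|^2$. Hence they are distinct, and $\beta_j\ge|q|^2\ge|k|^2$ for $j\ne0,1$.

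Let $a$ be the horizontal vector with $a\cdot q=0$ and $a\cdot k=1$. Since $|k\times q|\ge|k|^2$, we have $|a||q|\lesssim1$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$, and consider
\[
V=2sR\,\chi(Rt)\,a\sin(q\cdot x),\qquad 0\le t\le R^{-1},\quad 0\le s\le2 .
\]
This is a shear flow, and its cost is $\lesssim R+R^2|k|^{-2}$. The solution of \eqref{lin} starting from $\phi_k$ has the form $e^{-|k|^2t}\sum_jy_j(Rt)\phi_{k+jq}$, where
\[
y_j'=-R^{-1}\beta_jy_j+s\chi\,(y_{j+1}-y_{j-1}),\qquad y_j(0)=\delta_{j0}.
\]

We claim that $y_0(1)<0$ for $s=2$ and a suitable $R\lesssim|k|$. The energy identity gives $\sum y_j^2\le1$ and $\int_0^1\sum_{j\ne0,1}y_j^2\le R|k|^{-2}$. Comparing $(y_0,y_1)$ with a pure rotation, we get
\[
|y_0(1)-\cos2|\le3|k|R^{-1}+CR^{1/2}|k|^{-1}.
\]
Since $\cos2<-0.4$, the choice $R=30|k|$ works for all but finitely many $k$. For each remaining $k$, let $R\to\infty$. The solution at the final time tends to the inviscid one, $e_3\cos(k\cdot x-4\sin(q\cdot x))$. So $y_0(1)$ tends to the Bessel value $J_0(4)<0$, and the claim follows.

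For $s=0$ we have $y_0(1)=1$. Hence $y_0(1)=0$ for some $s$. For this control, $\Phi_V\phi_k$ is a nonzero combination of the $\phi_{k+jq}$ with $j\ne0$. These have distinct eigenvalues, all larger than $|k|^2$. So suitable multiples of $e^{-tA}\Phi_V\phi_k$ converge to one of them as $t\to\infty$.

\emph{Step 3: the space $Y$.}
By Steps 1 and 2, $\phi_k\psi^*\in\Sg_K$ for some $|k|>2K$. Let $Y$ be spanned by the fields $\re(\gamma\,(k\times p)e^{ip\cdot x})$ with $\gamma\in\mathbb C$, $|p|\le K$, and $p_3>0$. Then $\dim Y\gtrsim K^3$. For $W=\re(\gamma\,(k\times p)e^{i(p-k)\cdot x})$ we compute
\[
B_W\phi_k=\tfrac12\re\Big(ip_3\gamma\,(k\times p)\big(e^{ip\cdot x}+e^{i(p-2k)\cdot x}\big)\Big).
\]
Apply Duhamel's formula to combinations of the controls $\chi(t)W$. This gives controls $V_y$, linear in $y\in Y$, such that for small $y$
\[
\Phi_{V_y}\phi_k=y+r_y+O(\|y\|_2^2).
\]
Here $r_y$ is bounded and has only frequencies larger than $2K$.

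Now fix $y\in Y$ and put $y(t)=e^{-3K^2t}e^{tA}y=O(e^{-2K^2t})$. As $t\to\infty$, the cost of $V_{y(t)}$ tends to zero, and
\[
e^{3K^2t}e^{-tA}\Phi_{V_{y(t)}}\phi_k=y+O(e^{-K^2t}).
\]
Hence $y\psi^*\in\Sg_K$.
\end{proof}

\subsection{Separating the top multiplier}\label{sec:prep}
Switch $U$ on in unit time by a fixed scalar cutoff, run it for $j$ periods, and switch it off in the same way. This flow satisfies the bound in \eqref{size}. Its propagator is $P_j=R_+\Phi_U^jR_-$, where $R_\pm$ are the propagators of the two switches. By Lemma~\ref{lem:powers}, along a subsequence $\wedge^mP_j/\sigma_m(j)$ converges to an operator $\Omega_m$ of the form \eqref{Omega}. The families $(w_i)$ and $(\xi_i)$ are now only linearly independent. Also $\sigma_n(j)\to\infty$, since $n=D(U)$.

Take a nonzero $y\psi^*\in\Sg_1$. By Lemma~\ref{lem:sub}, there are $V,V'\in\RR$ such that the operator $\Phi_Vy\psi^*\Phi_{V'}\Omega_1$, which has rank at most one, has nonzero trace
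\[
\sum_i\alpha_{\{i\}}(\Phi_{V'}w_i,\psi)(\Phi_Vy,\xi_i).
\]
Choose a control of cost at most $C_0$ whose propagator $\Psi_0$ has a multiple very close to $y\psi^*$. Put $\Psi=\Phi_V\Psi_0\Phi_{V'}$. Then $|\mu_1(\Psi\Omega_1)|>|\mu_2(\Psi\Omega_1)|$. By \eqref{minors} and Lemma~\ref{lem:sub}, a small change of $V$ also gives $\Tr(\wedge^n\Psi\;\Omega_n)\ne0$. So $\wedge^n\Psi\;\Omega_n$ has a nonzero eigenvalue. It follows that for large $j$ in the subsequence, $\Phi=\Psi P_j$ satisfies
\begin{equation}\label{prep}
|\mu_1(\Phi)|>|\mu_2(\Phi)|,\qquad |\mu_1(\Phi)\cdots\mu_n(\Phi)|>1 .
\end{equation}
Fix such a $j$, so large that the switches and controls occupy less than a fraction $\delta/2$ of the total time.

Consider the spectral subspace of $\Phi$ for the eigenvalues of modulus at least $|\mu_n|$, and its Riesz projection $\Pi$. As $V$ varies, the restriction of $\Phi$ to the perturbed subspace is represented by a real matrix with first variation $\Pi\,\delta\Phi\,\Pi$. By Lemma~\ref{lem:sub}, this variation is arbitrary. Real matrices with at most two eigenvalues on each circle $|z|=r$ are dense. So after one more small change of $V$, we have \eqref{prep}, and the number $n'$ of Lemma~\ref{lem:powers} for $\Phi$ is at most $n+1$.

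\subsection{Sharing the growth}
From now on, $\sigma_m$, $w_i$, $\xi_i$, and $\alpha_I$ are those of Lemma~\ref{lem:powers} for this $\Phi$. Choose $K\sim n^{1/3}$ so that the space $Y$ of Lemma~\ref{lem:steer} has dimension larger than $n'$. There is a nonzero $y\in Y$ with $(\Phi_{V_*}y,\xi_i)=0$ for all $i\le n'$. By Lemma~\ref{lem:sub} and the implicit function theorem, for every $y'$ near $y$ there is $V\in\RR$ with $(\Phi_Vy',\xi_i)=0$ for all $i\le n'$.

Pick $V'\in\RR$ with $(\Phi_{V'}w_1,\psi)\ne0$. Follow $V'$ by a control whose propagator has a multiple close to $y\psi^*$. This gives a control of cost $\lesssim n^{1/3}$ whose propagator $\Psi_1$ sends $w_1$ to a multiple of such a $y'$. Hence, for some $V\in\RR$, the matrix
\[
g_{il}=(\Phi_V\Psi_1w_l,\xi_i),\qquad i,l\le n',
\]
has zero first column. By Lemma~\ref{lem:sub}, every nearby matrix is obtained from a control $V\in\RR$ that depends continuously on it.

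Let $M_j=\Phi_V\Psi_1\Phi^j$. By \eqref{Omega} and \eqref{minors}, along the subsequence and uniformly in $g$,
\begin{equation}\label{Fm}
\frac{\Tr\wedge^mM_j}{\sigma_m(j)}\to F_m(g)=\sum_{|I|=m}\alpha_I\det g_{II},\qquad 1\le m\le n .
\end{equation}
By \eqref{prep}, only sets $I$ containing $1$ contribute. So $F=(F_1,\dots,F_n)$ is linear in the first column. We take this column to be $x\in\R^n$, followed by a zero if $n'=n+1$.

The determinant of the linear map $x\mapsto F$ is a polynomial in the other columns, and it is not identically zero. Indeed, if $g_{l-1,l}=1$ for $l\ge2$ and all other entries of these columns vanish, then $\det g_{II}=0$ unless $I=\{1,\dots,m\}$, and $F_m=\pm x_m$. Fix the other columns, near their present values, so that $x\mapsto F$ is invertible. By \eqref{Fm} and the Brouwer degree, there is $\epsilon>0$ such that for all large $j$ in the subsequence some small $x$ gives
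\[
\Tr\wedge^mM_j=0\quad(1\le m<n),\qquad \Tr\wedge^nM_j=\epsilon\sigma_n(j).
\]

It remains to locate the zeros of
\[
\det(I-zM_j)=1+\epsilon\sigma_n(j)(-z)^n+\sum_{m>n}(-z)^m\Tr\wedge^mM_j .
\]
Write $s_i=s_i(\Phi^j)$. The trace norm of $\wedge^m\Phi^j$ is $\sum_{|I|=m}\prod_{i\in I}s_i$. Split each $I$ into its $n$ smallest elements and the rest. By \eqref{sing} and \eqref{Omega}, there is $C$ independent of $j$ such that
\[
|\Tr\wedge^mM_j|\le C\sigma_n(j)(Cs_n)^{m-n},\qquad m>n .
\]

Define $r_j$ by $\epsilon\sigma_n(j)r_j^n=3$. By \eqref{prep} and \eqref{sing}, we have $r_j\to0$ and $r_js_n=O((s_n/s_1)^{1/n})\to0$. So the sum over $m>n$ tends to zero uniformly on $|z|=r_j$. By Rouch\'e's theorem, $\det(I-zM_j)$ has $n$ zeros in $|z|<r_j$. Thus $M_j$ has at least $n$ eigenvalues outside the closed unit disc for large $j$.

The operator $M_j$ is the propagator of $j$ copies of the flow from Section~\ref{sec:prep}, followed by a control of cost $\lesssim n^{1/3}$ whose length does not depend on $j$. Take $j$ so large that this control occupies less than a fraction $\delta/2$ of the time, and extend the flow periodically. Finally, replace each occurrence of $V_*$ by a uniformly close smooth control, compactly supported in time, with comparable Lipschitz norm. The $n$ multipliers stay outside the unit disc. The resulting flow $u$ proves Theorem~\ref{thm:real} and \eqref{size}. \qed

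\section{Intermittent flows and Kolmogorov's dissipation wavenumber}

\subsection{A lattice of unstable vortices}
We use the following result of \cite[Section 2]{ABC}. There is a smooth, divergence-free, axisymmetric field $V$ without swirl, compactly supported in $\R^3$ away from the axis, such that the Euler vorticity equation linearized at $V$ has an eigenvalue $z_0$ with $\re z_0>0$. The eigenfunction is an axisymmetric azimuthal vorticity in $L^2$, supported in the support of $V$.

\begin{Lemma}\label{lem:vortex}
There is a divergence-free $V_0\in C_c^\infty(\R^3)$ and constants $a,C_1>0$ with the following property. For an integer $m\ge1$ and $\lambda\ge C_1m$, let
\begin{equation}\label{lattice}
U(x)=\sum_{j\in\Z^3}\lambda V_0\big(\lambda(x-2\pi j/m)\big).
\end{equation}
Then $\LL=-A-B_U$ has at least $m^3$ eigenvalues with real part at least $a\lambda^2$.
\end{Lemma}

\begin{proof}
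We first add viscosity in $\R^3$. On axisymmetric azimuthal fields $\omega\in L^2(\R^3)$, with velocity $w$ given by the Biot--Savart law, put
\[
\mathcal T\omega=V\cdot\nabla\omega-r^{-1}V_r\,\omega,\qquad \mathcal K\omega=r^{-1}w_r\,\nabla\times V-w\cdot\nabla(\nabla\times V).
\]
The linearized vorticity operator with viscosity $\epsilon$ is $\epsilon\Delta-\mathcal T+\mathcal K$. The operator $\mathcal K$ is compact by Rellich's theorem.

Let $\gamma(r)>0$ be smooth, constant near $0$ and $\infty$, and equal to $r^{-2}$ near the support of $V$. In the equivalent norm of $L^2(\gamma\,dx)$, the operator $\mathcal T$ is skew-adjoint and $\Delta$ is bounded above. So the resolvents $R_\epsilon(z)=(z+\mathcal T-\epsilon\Delta)^{-1}$ are bounded locally uniformly in $\re z>0$ as $\epsilon\to0$. They converge strongly to $R_0(z)$, because $H^2$ is a core for $\mathcal T$. Hence $R_\epsilon\mathcal K\to R_0\mathcal K$ in norm, locally uniformly. Since $I-R_0(z)\mathcal K$ is invertible for large $z$ but not at $z_0$, Hurwitz's theorem gives an unstable eigenvalue for some $\epsilon>0$.

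Put $V_0=V/\epsilon$. Returning to velocities, we obtain $z_*$ with $\re z_*>0$ and a nonzero $w\in L^6(\R^3)$ such that $w=\mathcal G(z_*)w$, where
\[
\mathcal G(z)w=-(z-\Delta)^{-1}\mathbb P\dv(V_0\otimes w+w\otimes V_0).
\]
The kernel of $(z-\Delta)^{-1}\mathbb P\dv$ is integrable, has zero mean, and is $O(|x|^{-4})$ at infinity. Let $\mathsf B$ be a ball containing the support of $V_0$. On $L^2(\mathsf B)$, the family $T(z)=1_{\mathsf B}\mathcal G(z)$ is compact and analytic, and it tends to zero as $z\to+\infty$.

Let $R=2\pi\lambda/m$. For $\vartheta\in\frac{2\pi}m\{0,\dots,m-1\}^3$, define
\[
W(x)=\sum_{j\in\Z^3}e^{ij\cdot\vartheta}\big(\mathcal G(z)w\big)(x-Rj),\qquad T_\vartheta(z)w=W|_{\mathsf B}.
\]
Then $\|T_\vartheta(z)-T(z)\|=O(R^{-4})$, uniformly in $\vartheta$ and locally uniformly in $z$. If $C_1$ is large, Hurwitz's theorem gives, for each $\vartheta$, a nonzero fixed point of $T_\vartheta(z)$ for some $z$ with $\re z\ge a:=\frac12\re z_*$. Then $W(\lambda x)$ is an eigenfunction of $\LL$ on $\T^3$ with eigenvalue $\lambda^2z$. These $m^3$ eigenfunctions belong to different characters of the translation group of the lattice, so they are linearly independent.
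\end{proof}

We take $C_1$ so large that the vortices in \eqref{lattice} are disjoint. By scaling,
\begin{equation}\label{normsU}
\|\nabla U\|_2^2\sim\|U\|_4^4\sim m^3\lambda,\qquad \|\nabla U\|_{5/2}^{5/2}\sim m^3\lambda^2 .
\end{equation}
The field $U$ is $2\pi/m$-periodic with zero mean, so $U_q=0$ for $\lambda_q\ll m$. Each vortex has $L^1$ norm $\sim\lambda^{-2}$, so $\|U_q\|_\infty\lesssim\lambda_q^3\lambda^{-2}$ for $m\lesssim\lambda_q\le\lambda$. For $\lambda_q\ge\lambda$ we have $\|U_q\|_\infty\lesssim\lambda^3\lambda_q^{-2}$. Summing, and using $\|F[U]\|_{H^{-1}}\lesssim\|\nabla U\|_2+\|U\|_4^2$, we obtain
\begin{equation}\label{SU}
S_d[U]+\|U\|_4^4\lesssim m^3\lambda+\lambda^{d+1},\qquad 0\le d\le3 .
\end{equation}

\subsection{The slowly decaying modes}
Since $\LL$ is not self-adjoint, there is no variational reason for the slowly decaying Stokes modes to survive the insertion of the vortices. We show that enough of them do by means of a perturbation determinant, in the spirit of \cite{BGK}.

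\begin{Lemma}\label{lem:slow}
If $C_1$ is large enough, the steady flow \eqref{lattice} satisfies $D(U)\gtrsim(m^3\lambda^2)^{3/5}$.
\end{Lemma}

\begin{proof}
Put $h=m^3\lambda^2$, $\tau=\lambda^{-2}$, $\Phi=e^{\tau\LL}$, and $\Phi_0=e^{-\tau A}$. We first claim that
\begin{equation}\label{schatten}
\sum_is_i(\Phi-\Phi_0)^{1/2}\lesssim m^3 .
\end{equation}
Rescale so that the vortices have unit size and $\tau=1$. All derivatives of $U$ are then bounded uniformly. By Duhamel's formula, $((\Phi-\Phi_0)w,\xi)$ is a sum of $m^3$ terms
\[
\int_0^1\!\!\int_{\mathsf B'}\big(U\otimes e^{s\LL}w+e^{s\LL}w\otimes U\big):\nabla e^{-(1-s)A}\xi\,dx\,ds,
\]
where $\mathsf B'$ is a translate of $\mathsf B$. By the energy estimate, both factors define bounded maps from $H$ to $L^2_{s,x}$.

Split the integral at $s=1/2$. On each half, parabolic smoothing shows that one of the factors maps $H$ boundedly into $H^9_{s,x}$, uniformly in the size of the torus. On a bounded four-dimensional cylinder, the embedding $H^9\subset L^2$ has singular values $O(i^{-9/4})$. So each half of each term has $\sum s_i^{1/2}\lesssim1$. This quantity is subadditive by Rotfel'd's inequality, and \eqref{schatten} follows.

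For $|z|=1$, let
\[
\Theta(z)=\frac{\det(I-z\Phi)}{\det(I-z\Phi_0)}=\det\big(I-z(\Phi-\Phi_0)(I-z\Phi_0)^{-1}\big).
\]
Since $0\le\Phi_0<I$, we have $\|(I-z\Phi_0)^{-1}\|\le2/|1-z|$. Weyl's inequality, the bound $\log(1+x)\le\sqrt x$, and \eqref{schatten} give $\log|\Theta(z)|\le Cm^3|1-z|^{-1/2}$. By Jensen's formula, the mean of $\log|\Theta|$ over the circle is nonnegative. Therefore $\log|\Theta|$ has $L^1$ norm $\lesssim m^3$.

Let $\tilde\mu=\mu$ if $|\mu|\le1$, and $\tilde\mu=1/\bar\mu$ otherwise. For $j\ge1$, the $j$th Fourier coefficient of $\log|1-\mu z|$ is $-\tilde\mu^j/(2j)$. Hence
\[
\Big|\sum_i\tilde\mu_i(\Phi)^j-\Tr\Phi_0^j\Big|\lesssim m^3j .
\]
Let $z_i$ be the eigenvalues of $\LL$, in order of decreasing real part. For $t=j\tau\le1$ we conclude that
\[
\sum_i\min\{1,e^{t\re z_i}\}\ge\Tr e^{-tA}-Cht\ge c_1t^{-3/2}-Cht .
\]
Fix a small absolute constant $c_2$ such that the right side is at least $\frac12c_1t^{-3/2}$ whenever $t\le2c_2h^{-2/5}$. Since $h\le C_1^{-3}\lambda^5$, for large $C_1$ there is a multiple $t$ of $\tau$ in $[c_2h^{-2/5},2c_2h^{-2/5}]$. We fix this $t$.

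By \eqref{tr1} with $u^\sharp=0$ and by \eqref{normsU}, we have $\re z_i\le-ci^{2/3}$ for $i\ge Ch^{3/5}$. So for a large constant $R$, the indices $i>Rt^{-3/2}$ contribute at most $\frac18c_1t^{-3/2}$ to the sum. For a large constant $R'$, the remaining indices with $t\re z_i<-R'$ contribute at most the same amount. Therefore at least $\frac14c_1t^{-3/2}\sim h^{3/5}$ eigenvalues satisfy $\re z_i\ge-Ch^{2/5}$.

Let $n=\max\{m^3,\lfloor c_3h^{3/5}\rfloor\}$ with $c_3$ small. By Lemma~\ref{lem:vortex},
\[
\sum_{i\le n}\re z_i\ge ah-Cc_3h>0 .
\]
Thus $D(U)\ge n\gtrsim h^{3/5}$.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:LL}]
For large $\lambda$, take
\[
m=\max\{1,\lfloor\lambda^{d/3}/C_1\rfloor\},
\]
so that $m^3\sim\lambda^d$. By \eqref{normsU} and \eqref{SU}, the steady flow $U$ satisfies \eqref{Ud}, with $\E\sim\lambda^{d+1}$ and $\kappa_d\sim\lambda$. Lemma~\ref{lem:slow} and the upper bound give $D(U)\sim\lambda^{3(d+2)/5}$.

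Apply Theorem~\ref{thm:real} with $\delta=1/2$. We have $D(U)^{2/3}\lesssim\lambda^{2(d+2)/5}\le\lambda^{d+1}$. So by \eqref{size}, the periodic flow $u$ and its force $f=F[u]$ satisfy
\[
\sup_t\big(Z_d(u)+\|f\|_{H^{-1}}^2\big)\lesssim\lambda^{d+1}\lesssim\av{\|\nabla u\|_2^2}\le\av{\|f\|_{H^{-1}}^2}.
\]
Thus $u$ satisfies \eqref{Ud}, with $\kappa_d\sim\lambda$ and $N(u)\gtrsim\lambda^{3(d+2)/5}$. This proves (a).

For $d=0$ we have $G^2\sim\lambda$ and $N(u)\gtrsim\lambda^{6/5}\sim G^{12/5}$. Theorem~\ref{thm:LL} now follows from \eqref{dimN} and \eqref{etaG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
Suppose that $2\le n\le m^3$, $\lambda\ge C_1m$, and $m^3\gtrsim\lambda^d$. Choose $\theta\sim n^{2/3}\lambda^{-2}\lesssim1$ so that $a\lambda^2\theta$ exceeds the $n$th eigenvalue of $A$. Consider the flow that switches $U$ on, keeps it for time $j\theta$, switches it off, applies a control $V\in\RR$, rests for time $j$, and applies a control $V'\in\RR$. Its propagator is
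\[
M_j=\Phi_{V'}\,e^{-jA}\,\Phi_V\,R_+e^{j\theta\LL}R_- .
\]

Apply Lemma~\ref{lem:powers} to $e^{\theta\LL}$ and to $e^{-A}$, marking the objects for the latter with primes. By the choice of $\theta$, we have $\sigma_n(j)\sigma_n'(j)\to\infty$. Along a subsequence, $\wedge^nM_j/(\sigma_n\sigma_n')$ converges to a finite rank operator with trace
\[
\sum_{|I|=|J|=n}\alpha_I\alpha_J'\det g_{JI}\det g'_{IJ},\qquad g_{li}=(\Phi_VR_+w_i,\xi_l'),\quad g'_{il}=(\Phi_{V'}w_l',R_-^*\xi_i).
\]
This polynomial in $(g,g')$ equals $1$ when both matrices are the $n\times n$ identity bordered by zeros. By Lemma~\ref{lem:sub}, it is nonzero for some $V,V'$. Then $|\mu_1(M_j)\cdots\mu_n(M_j)|>1$ for arbitrarily large $j$.

Take $j$ large, smooth the controls as before, and apply Theorem~\ref{thm:real} to the resulting periodic flow with $\delta$ small. The switches and controls make a negligible contribution to time averages, since \eqref{size} does not depend on $\delta$. By \eqref{normsU} and \eqref{SU}, we obtain a smooth periodic solution $u$ with
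\[
N(u)\ge n,\qquad \av{S_d[u]}\lesssim\E\sim\theta m^3\lambda\sim n^{2/3}m^3\lambda^{-1}.
\]
In particular, $u$ satisfies \eqref{Ad} and $G^2\sim\E$.

If $1\le d\le3$, take $m=\lfloor\lambda^{d/3}/C_1\rfloor$ and $n=m^3\sim\lambda^d$. Then $\E\sim\lambda^{(5d-3)/3}\to\infty$ and $n\sim\E^{3d/(5d-3)}$, which proves (b).

If $d<1$, fix any $n\ge2$ and take $m=\lceil\max\{n,\lambda^d\}^{1/3}\rceil$. Then $\E\sim n^{2/3}\max\{n,\lambda^d\}\lambda^{-1}\to0$ as $\lambda\to\infty$, which proves (c).
\end{proof}

\end{document}
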